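# A one-sided Liouville theorem on ℤ^d with the optimal exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let d ≥ 3 and K = ⌊d/2⌋+1. We prove that a harmonic function on ℤ^d is constant if, for all large n, it is negative at no more than εn^K points of [−n,n]^d when d is odd, or n^K/(log n)^C points when d is even. The exponent K is optimal in every dimension. The main step is a propagation-of-smallness inequality with the same exponent.

## 1. Introduction

Let $T_iu(x)=u(x+e_i)$, $W_i=T_i+T_i^{-1}$ and $\Delta=\sum_iW_i-2d$. Put $Q_n=[-n,n]^d\cap\mathbb Z^d$ and $Q_n(x)=x+Q_n$. A real function $u$ is *harmonic in $Q_n$* if $\Delta u=0$ on $Q_{n-1}$. Write
$$K=\lfloor d/2\rfloor+1,\qquad M(n)=\max_{Q_n}|u|,\qquad \nu(n)=\#\{x\in Q_n:u(x)<0\}.$$
Constants $c,C>0$ depend only on $d$.

### Previous results

Buhovsky, Logunov, Malinnikova and Sodin [BLMS] proved that a harmonic function on $\mathbb Z^2$ is constant if $|u|\le1$ at all but $\varepsilon n^2$ points of $Q_n$ for all large $n$. Bou-Rabee, Cooperman and Ganguly [BCG] extended this to periodic planar graphs. Gaitan Montejo, Garzón and Madrid [GGM] showed that on $\mathbb Z^2$ the one-sided condition $\nu(n)\le\varepsilon n^2$ suffices.

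For $d\ge3$, small density of the exceptional set is not enough. Following [BLMS] and Wang [W], take $k=d-K$ and $b+b^{-1}=4k+2$. Then
$$u(x)=b^{x_{2k+1}}\prod_{j=1}^k(-1)^{x_{2j}}\mathbf 1_{\{x_{2j-1}+x_{2j}=0\}}\tag{1}$$
is harmonic and has only $(2n+1)^K$ nonzero values in $Q_n$.

This leaves the problem of finding how large the exceptional set may be when $d\ge3$. To my knowledge it was open in every such dimension, even under the two-sided hypothesis. The closest results are the following lower bounds in $Q_n$, for $u(0)=1$.

- Li and Zhang [LZ]: for $d=3$, $|u|\ge e^{-Cn}$ at $n^p$ points, for some $p>3/2$.
- Liu, Shi and Zhang [LSZ]: $|u|\ge e^{-Cn^2}$ at $cn^{\lceil d/2\rceil}/\log n$ points. Both this result and [LZ] allow a bounded potential.
- Wang [W]: $u\ne0$ at $cn^2$ points for $d=3$, and at $cn^{d^2/(2d-1)}$ points for $d\ge4$.

### New results

**Theorem 1.** For each $d\ge3$ there are $\varepsilon,C>0$ with the following property. Let $u$ be harmonic on $\mathbb Z^d$, and suppose that for all large $n$
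$$\nu(n)\le\begin{cases}\varepsilon n^K,&d\text{ odd},\\ n^K(\log n)^{-C},&d\text{ even}.\end{cases}$$
Then $u$ is constant.

Applying this to $1-u$ gives the same conclusion when the set $\{|u|>1\}$ is this sparse. By (1), the threshold is sharp up to the constant in odd dimensions. In even dimensions it is sharp up to the logarithmic factor, which I have not been able to remove.

Theorem 1 follows from the next two results.

**Theorem 2.** Let $d,n\ge3$. Put $L=C$ for odd $d$ and $L=(\log n)^C$ for even $d$, with $C$ large. Let $u$ be harmonic in $Q_{6n}$ with $|u|\le M$, and let $0<B\le M$. If $|u|\le B$ at all but at most $n^K/L$ points of $Q_{6n}$, then
$$|u(0)|\le e^{Ln}B^{1/L}M^{1-1/L}\qquad\text{and}\qquad|u(0)|\le e^{Cn^d}B.\tag{2}$$

Letting $B\to0$ also proves the support bound $cn^K$ conjectured in [W] for all odd $d$, and proves it up to a power of $\log n$ for even $d$.

**Theorem 3.** There are $a_0,\varepsilon_0>0$ such that a harmonic function on $\mathbb Z^d$ is constant if $M(n)\le e^{a_0n}$ and $\nu(n)\le\varepsilon_0n^d$ for all large $n$.

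For $d=2$, Theorem 3 is contained in [GGM].

### Method and credits

The starting point is Wang's position–translation principle: multiply by a polynomial vanishing on the exceptional set, and use commutators to convert the multiplier into translations. Section 5 applies it with a nonnegative polynomial to turn a sign condition into a size bound. Bou-Rabee [B] also uses polynomial multipliers, to study stationary harmonic functions.

In generating form, the principle says that a polynomial times the heat kernel is a short combination of translates of that kernel. Section 2 proves a variant in which the translates also avoid the exceptional set. We apply it one coordinate at a time, as Li [Li] does with his Pascal uncertainty principle. The extra factor of $n$ in even dimensions comes from a zero estimate modelled on Shidlovskii's lemma [S].

## 2. An uncertainty principle on ℤ

On $\mathbb Z$ write $e^{tW}=\sum_hg_h(t)T^h$, where
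$$g_h(t)=\sum_{i,j\ge0,\ i-j=h}\frac{t^{i+j}}{i!\,j!}=I_h(2t).$$
These series have nonnegative coefficients. Also $g_h=g_{-h}$ vanishes to order $|h|$ at $0$, and $\sum_hg_h=e^{2t}$.

**Lemma 4.** Let $1\le k\le r\le n$, $0<\tau\le1$ and $t=\tau n$. Let $X\subset[-r,r]$ and $Y\ni0$ be $k$-element sets of integers. There is $\varphi:X\to\mathbb R$ with $|\varphi|\le C^n\tau^{-4r}$ and
$$\sum_{x\in X}\varphi(x)g_{y-x}(t)=\mathbf 1_{\{y=0\}}\qquad(y\in Y).$$

*Proof.* **Positivity.** List $X$ and $Y$ in increasing order. Taking the $k$-th exterior power of $e^{tW}$ gives the Karlin–McGregor formula [KM]
$$\det(g_{y_j-x_l}(t))=\sum_{N\ge0}w_N\,t^N/N!.$$
Here $w_N$ counts the ways to pass from $X$ to $Y$ in $N$ moves, each sending one point to an unoccupied neighbour. So all minors of the kernel $g_{y-x}(t)$ are positive.

Let $\varphi_j$ be the function on $X$ for which $\psi_j(y)=\sum_x\varphi_j(x)g_{y-x}(t)$ equals $\mathbf 1_{\{y=y_j\}}$ on $Y$. By Cramer's rule, $\varphi_j(x_l)$ has sign $(-1)^{j+l}$. We must bound $|\varphi_i(x_l)|$, where $y_i=0$.

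**Reduction to intervals.** Let $j>i$, and replace $y_j$ by an integer $y'\in(y_{j-1},y_j)$. Then $\varphi_i$ becomes
$$\varphi_i-\frac{\psi_i(y')}{\psi_j(y')}\varphi_j.$$
By Cramer's rule, $\psi_j(y')>0$ and $\psi_i(y')$ has sign $(-1)^{j-i-1}$. Both terms therefore have sign $(-1)^{i+l}$ at $x_l$, and $|\varphi_i(x_l)|$ increases. The case $j<i$ is symmetric.

Thus this entry of the inverse matrix increases in modulus when the other points of $Y$ move towards $y_i$. By transposition, the same holds when the other points of $X$ move towards $x_l$. We may therefore replace both sets by intervals. Up to transposition, it remains to bound the inverse of
$$G=(g_{\sigma+j-i}(t))_{0\le i,j<k},\qquad0\le\sigma\le2r.$$

**Intervals.** Let $(h)_j=h(h-1)\cdots(h-j+1)$ and $\mu(h)=t^{2h+\sigma}/(h!(h+\sigma)!)$. Then
$$G_{ij}=t^{-i-j}\sum_{h\ge0}\mu(h)\,(h)_j\,(h+\sigma)_i.$$
Given $v\in\mathbb R^k$, put $f(h)=\sum_jv_jt^{-j}(h)_j$ and $F=\max_{h=0,\dots,k-1}|f(h)|$. Newton's formula gives $|v_j|\le(2t)^jF/j!\le e^{2n}F$. Lagrange interpolation gives
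$$|f|\le\frac{(6n)^{k-1}}{(k-1)!}F\le e^{6n}F\quad\text{on }[-\sigma,k-1].$$
Hence the Newton expansion $f(h)=\sum_{i<k}c_i(h+\sigma)_i$ satisfies $\sum|c_i|t^i\le e^{8n}F$. Since $\mu(h)\ge(\tau/3)^{4r}$ for $h<k$,
$$(\tau/3)^{4r}F^2\le\sum_h\mu(h)f(h)^2=\sum_ic_it^i(Gv)_i\le e^{8n}F\,\|Gv\|_\infty.$$
Thus $\|v\|_\infty\le C^n\tau^{-4r}\|Gv\|_\infty$. ∎

**Corollary 5.** Let $Y\subset[-n,n]\cap\mathbb Z$ with $|Y|\le r\le n/2$. Let $v:\mathbb Z\to\mathbb R$ be bounded, and put $w=e^{\tau nW}v$ with $0<\tau\le1$. Then
$$|v(0)|\le C^n\tau^{-4r}\Big(\max_{|y|\le n,\ y\notin Y}\big(|v(y)|+|w(y)|\big)+\tau^{n/2}\|v\|_\infty\Big).$$

*Proof.* We may assume $0\in Y$. Choose $X\subset[-r,r]\setminus Y$ with $|X|=|Y|$, take $\varphi$ from Lemma 4, and let $\psi=e^{\tau nW}\varphi$. Then
$$v(0)=\sum_{x\in X}\varphi(x)w(x)-\sum_{y\notin Y}\psi(y)v(y).$$
Now use $\|\psi\|_1\le e^{2n}\|\varphi\|_1$ and $\sum_{|y|>n}|\psi(y)|\le\tau^{n/2}e^{2n}\|\varphi\|_1$. ∎

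## 3. Separating two sums of Bessel products

This section is needed only for even $d$. Put $s=d/2$ and $\lambda=2d$. For an integer vector $h$ let $g_h=\prod_ig_{h_i}$. For a power series $\Phi=\sum\Phi_jt^j$ put $\|\Phi\|=\sum|\Phi_j|n^j$. An *$m$-cube* is a product of intervals of $m$ consecutive integers.

**Lemma 6.** There is $c_0>0$ such that the following holds for integers $1\le\kappa\le m$ with $\kappa m\le c_0n$. Let each of $\Phi,\Psi$ be a real linear combination of functions $g_h$, with $h$ ranging over at most $\kappa$ $m$-cubes in $\mathbb Z^s$. Suppose that $\|\Phi\|\le M$, and that the coefficients of $\Phi-e^{\lambda t}\Psi$ of order less than $n$ have modulus at most $1$. Then, for $0<\tau\le1/2$,
$$|\Phi(\tau n)|\le n^{Cn^2/m}\,\tau^{-m}\,(1+M\tau^{n/2}).$$

*Proof.* **Step 1: a differential system.** Let $\theta=t\,d/dt$. The Bessel identities read
$$\theta\binom{g_h}{g_{h+1}}=\begin{pmatrix}h&2t\\2t&-h-1\end{pmatrix}\binom{g_h}{g_{h+1}},\qquad g_{h+1}=g_{h-1}-\frac ht\,g_h.\tag{3}$$
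For each cube of $\Phi$, with lowest corner $z$, list the functions $g_{z+\epsilon}$, $\epsilon\in\{0,1\}^s$. Collect them all in a column vector $y^{(1)}$. Form $y^{(2)}$ in the same way from $\Psi$, and multiply it by $e^{\lambda t}$.

The vector $y=(y^{(1)},y^{(2)})$ has length $\rho\le2^{s+1}\kappa$. It satisfies $\theta y=\mathcal By$, where $\mathcal B$ is block diagonal with polynomial entries of degree at most one. The blocks are tensor products of the systems (3), with $\lambda tI$ added in the second group.

By the recurrence in (3), there is a row vector $P_*=(P_*^{(1)},P_*^{(2)})$ of real polynomials of degree at most $sm$ such that
$$P_*^{(1)}y^{(1)}=t^{sm}\Phi,\qquad P_*y=t^{sm}(\Phi-e^{\lambda t}\Psi).$$
Let $\mathcal P$ be the space of row vectors of real polynomials of degree at most $D=(s+1)m$. For small $c_0$ we have $\rho(D+\rho)\le n/4$. In particular $\dim\mathcal P\le n/4$ and $sm\le n/4$.

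**Step 2: a zero estimate.** We claim that every $P\in\mathcal P$ satisfies
$$\operatorname{ord}_0(P^{(1)}y^{(1)})\ge\operatorname{ord}_0(Py)-n/4.\tag{4}$$
The operator $\mathcal DP=\theta P+P\mathcal B$ satisfies $(\mathcal DP)y=\theta(Py)$. It makes $\mathbb C(t)^\rho$ a direct sum $\mathcal M_1\oplus\mathcal M_2$ of differential modules.

For any differential module, consider the coefficient of $t$ in the expansion at infinity of the trace of its matrix. This number is independent of the basis, since a change of basis adds to the trace a term $\theta f/f$ with $f$ rational.

By the recurrence, all the systems (3) are isomorphic over $\mathbb C(t)$ to the Bessel system of order $0$. Its differential Galois group is $SL_2(\mathbb C)$ [Ko]. Hence every subquotient of $\mathcal M_1$ corresponds to an algebraic representation of $SL_2$ [PS, Ch. 2]. Such a representation has trivial determinant, so the invariant above is $0$. For a subquotient of $\mathcal M_2$, the invariant is consequently $\lambda$ times the dimension. Since $\lambda\ne0$, the two modules have no common nonzero subquotient.

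Let $\mathcal N$ be the $\mathbb C(t)$-span of the vectors $\mathcal D^jP$, $j\ge0$. The modules
$$\operatorname{pr}_1\mathcal N/(\mathcal N\cap\mathcal M_1)\quad\text{and}\quad\operatorname{pr}_2\mathcal N/(\mathcal N\cap\mathcal M_2)$$
are isomorphic, so both vanish. Therefore $(P^{(1)},0)\in\mathcal N$.

Assume $P\neq0$. The vectors $\mathcal D^jP$ with $j<\dim\mathcal N$ form a basis of $\mathcal N$ and have polynomial entries of degree at most $D+\rho$. They have a nonzero maximal minor $f$, of degree at most $\rho(D+\rho)\le n/4$. By Cramer's rule, $f\cdot(P^{(1)},0)=\sum_ja_j\mathcal D^jP$ with polynomials $a_j$. Thus
$$f\,P^{(1)}y^{(1)}=\sum_ja_j\,\theta^j(Py).$$
Since $\theta$ does not lower the order at $0$, (4) follows.

**Step 3: an approximate version.** Give $\mathcal P$ the Euclidean norm of coefficients. Let $\mathbf RP$ list the coefficients of $Py$ of order less than $n$. Let $\mathbf FP$ list those of $P^{(1)}y^{(1)}$ of order less than $3n/4$. By (4), $\ker\mathbf R\subset\ker\mathbf F$.

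The $j$-th coefficients of $g_h$ and $e^{\lambda t}g_h$ lie in $\mathbb Z/j!$ and are bounded by $C$. So $n!\,\mathbf R$ is an integer matrix. As $n\ge1/c_0$ is large, both it and $\mathbf F$ have norm at most $H=n^{2n}$.

The product of the nonzero singular values of an integer matrix is at least $1$. Hence fewer than $m$ nonzero singular values of $n!\,\mathbf R$ are below $H^{-n/m}$. Let $\mathcal P'$ be the orthogonal complement of the corresponding right singular vectors. It has codimension less than $m$. Discarding the component in $\ker\mathbf R$ gives
$$|\mathbf FP|\le H^{n/m+2}\,|\mathbf RP|\qquad(P\in\mathcal P').$$

By counting dimensions, there is a real polynomial $q$ of degree less than $m$ with $qP_*\in\mathcal P'$ and $\max_{|z|=1}|q|=1$. The entries of $\mathbf R(qP_*)$ have modulus at most $m$. So the coefficients of $q\Phi$ of order less than $n/2$ are bounded by $n^{Cn^2/m}$. Also $\|q\Phi\|\le mn^mM$. Therefore
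$$|q(z)\Phi(z)|\le n^{Cn^2/m}(1+M\tau^{n/2})\qquad(|z|\le2\tau n).$$

Choose a circle about $0$, with radius in $[\tau n,2\tau n]$, at distance at least $\tau n/(2m)\ge\tau/2$ from all zeros $z_j$ of $q$. On it,
$$|q(z)|\ge\prod_j\frac{|z-z_j|}{1+|z_j|}\ge\Big(\frac\tau{6n}\Big)^m.$$
The maximum principle for $\Phi$ completes the proof. ∎

## 4. Proof of Theorem 2

Partition $\mathbb Z^d$ into $m$-cubes, the cube of $x$ having index $(\lfloor x_i/m\rfloor)_i$.

**Proposition 7.** Let $m\ge1$ and $\Gamma=C^n$ if $d$ is odd. Let $m\ge\sqrt n$ and $\Gamma=n^{Cn^2/m}$ if $d$ is even. Let $u$ be harmonic in $Q_{3n}$ with $|u|\le M$, and let $B>0$. If $E=\{x\in Q_{3n}:|u(x)|>B\}$ meets at most $c(n/m)^K$ cubes of the partition, then $|u(0)|\le\Gamma\sqrt{BM}$.

*Proof.* We may assume $E\neq\emptyset$ and $B=1\le M$. Extend $u$ by zero outside $Q_{3n}$, and let $\mathcal E$ be the set of indices of the cubes meeting $E$.

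Fix a small $c_1\le\min(c_0,1)$, and put $c=(c_1/3)^K$, $\kappa=\lfloor c_1n/m\rfloor$ and $r=2\kappa m$. Since $E\ne\emptyset$, we have $c_1n/m\ge3$. Thus $|\mathcal E|<\kappa^K$, and $4dr+m\le n/4$ if $c_1$ is small.

For $S\subset\{1,\dots,d\}$ put
$$U_S(x;t)=\exp\Big(t\sum_{i\in S}W_i\Big)u(x)=\sum_{h\in\mathbb Z^S}g_h(t)\,u(x+h),$$
$$\mathcal E_S(x)=\{z\in\mathcal E:z_i=\lfloor x_i/m\rfloor\text{ for all }i\in S\}.$$
A *state of level $i$* consists of a partition $S\sqcup F=\{1,\dots,i\}$ and a point $x\in Q_n$ with $x_j=0$ for $j>i$, such that
$$|\mathcal E_S(x)|<\kappa^{K-|S|},\qquad|\mathcal E_F(x)|<\kappa^{K-|F|}.\tag{5}$$
The state of level $0$ has $U_\emptyset(0;t)=u(0)$.

Given a state of level $i-1$, call an integer *heavy* if it is the $i$-th coordinate of more than a fraction $1/\kappa$ of $\mathcal E_S(x)$ or of $\mathcal E_F(x)$. Let $Y$ be the set of integers $y\in[-n,n]$ with $\lfloor y/m\rfloor$ heavy. Then $|Y|\le r$. For every other $y\in[-n,n]$, replacing $x$ by $x+ye_i$ and adding $i$ to either $S$ or $F$ gives a state of level $i$.

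Apply Corollary 5 to $v(y)=U_S(x+ye_i;\tau n)$. Here $w(y)=U_{S\cup\{i\}}(x+ye_i;\tau n)$ and $\|v\|_\infty\le e^{2dn}M$. After $d$ steps we obtain
$$|u(0)|\le C^n\tau^{-4dr}\Big(\max_{\text{level }d}|U_S(x;\tau n)|+\tau^{n/2}M\Big).\tag{6}$$

Fix a state of level $d$. Since $\sum_{S}W_i=2d-\sum_FW_i+\Delta$, harmonicity gives
$$U_S(x;t)\equiv e^{2dt}\,U_F(x;-t)\pmod{t^n}.$$
Let $\Phi$ and $\Psi$ be the parts of $U_S(x;t)$ and $U_F(x;-t)$ contributed by points of $E$. The omitted parts have norm at most $e^{2dn}$, and $\|\Phi\|\le e^{2dn}M$. So the truncation of $\Phi-e^{2dt}\Psi$ below order $n$ has norm at most $C^n$. There are three cases.

- If $|F|\ge K$, then $\Phi=0$ by (5).
- If $|S|\ge K$, then $\Psi=0$ by (5), and so $|\Phi(\tau n)|\le C^n(1+M\tau^n)$.
- Otherwise $d$ is even and $|S|=|F|=K-1=d/2$. By (5), each of $\Phi,\Psi$ involves fewer than $\kappa$ cubes. Also $g_h(-t)=\pm g_h(t)$ and $\kappa\le m$. So Lemma 6 applies after division by $C^n$.

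In all cases (6) yields $|u(0)|\le\Gamma\tau^{-n/4}(1+M\tau^{n/2})$ for $\tau\le1/2$. Take $\tau=\frac12M^{-2/n}$ and enlarge $C$. ∎

**The first inequality in (2).** For odd $d$, use Proposition 7 with $m=1$.

Let $d$ be even. Normalize $B=1$ and put $E=\{x\in Q_{6n}:|u(x)|>1\}$. We may assume $n$ is large, since otherwise $E$ is empty. Define
$$n_0=n,\qquad n_{j+1}=\big\lceil\max\big(\sqrt{n_j},\,n_j^2/(4n)\big)\big\rceil,$$
stopping at the first $J$ with $n_J<16$. Then $n_{j+1}\le n_j/2$.

While the second term is the maximum, $n_{j+1}/n\le\frac12(n_j/n)^2$. Afterwards $n_{j+1}=\lceil\sqrt{n_j}\rceil$. Hence $J\le C\log\log n$. Since $n_j^2/n_{j+1}\le4n$, Proposition 7 holds for every pair $(n_j,n_{j+1})$ with the common factor $\Gamma=n^{Cn}$.

Put $B_J=1$ and $B_j=\Gamma\sqrt{B_{j+1}M}$, so that $B_0\le\Gamma^2M^{1-2^{-J}}$. It suffices to show that $|u(0)|\le B_0$.

Suppose not, and put $x_0=0$. Given $x_j$ with $|u(x_j)|>B_j$, Proposition 7 provides more than $c(n_j/n_{j+1})^K$ points of $Q_{3n_j}(x_j)$, in distinct cubes of an $n_{j+1}$-partition, at which $|u|>B_{j+1}$. The cubes of radius $6n_{j+1}$ about these points lie in $Q_{6n_j}(x_j)$ and have bounded overlap. So one of the points, $x_{j+1}$, satisfies
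$$|E\cap Q_{6n_{j+1}}(x_{j+1})|\le C\,(n_{j+1}/n_j)^K\,|E\cap Q_{6n_j}(x_j)|.$$
Finally $x_J\in E$, so $1\le C^J(16/n)^K|E|$. This contradicts $|E|\le n^K/L$ when the exponent in $L$ is large.

**The second inequality in (2).** Let $E$ be the exceptional set. Letting $B\to0$ in the first inequality shows that any function harmonic in $Q_{6n}$ and vanishing off $E$ vanishes at $0$. Hence $\delta_0$ lies in the span of the vectors $\delta_x$, $x\in Q_{6n}\setminus E$, and $\Delta\delta_x$, $x\in Q_{6n-1}$.

These are integer vectors of Euclidean norm at most $4d$. Choose a basis among them. By Cramer's rule and Hadamard's inequality, the coefficients of $\delta_0$ are at most $(4d)^{|Q_{6n}|}$ in modulus. Pairing with $u$ gives $|u(0)|\le e^{Cn^d}B$. ∎

## 5. From signs to growth

From now on $u$ is harmonic on all of $\mathbb Z^d$.

**Lemma 8** (Wang [W]). If $q$ is a polynomial of degree at most $m$, then $\Delta^{m+1}(qu)=0$.

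*Proof.* We have $\Delta(qu)(x)=\sum_{|e|=1}(q(x+e)-q(x))\,u(x+e)$. Each term is a harmonic function times a polynomial of lower degree. Induct on $m$. ∎

**Lemma 9.** Let $1\le k\le n$, $E\subset Q_n$ and $\alpha=\frac12(k/5n)^d$. There is a polynomial $q$ of degree at most $4dk$ such that $0\le q\le1$ on $Q_n$, $q=0$ on $E$, and $q\ge\alpha$ at all but at most $|E|/\alpha$ points of $Q_n$.

*Proof.* Let $V\subset\ell^2(Q_n)$ consist of the real polynomials of degree at most $2k$ in each variable. Take an orthonormal basis $(f_i)$ of the subspace vanishing on $E$. Complete it to an orthonormal basis of $V$ by at most $|E|$ vectors $\tilde f_j$. Put $q=\sum f_i^2$ and $\tilde q=\sum\tilde f_j^2$. For $x\in Q_n$,
$$q(x)+\tilde q(x)=\max_{0\ne f\in V}f(x)^2/\|f\|_2^2\le1.$$

Define a polynomial $\chi$ of degree $2k$ by $\chi(\sin\phi)=\sin((2k+1)\phi)/((2k+1)\sin\phi)$. It satisfies $\chi(0)=1$ and $|\chi(j/2n)|\le\min(1,n/(k|j|))$ for $|j|\le2n$. So $f(y)=\prod_i\chi((y_i-x_i)/2n)$ has $f(x)=1$ and $\|f\|_2^2\le(5n/k)^d$.

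Thus $q+\tilde q\ge2\alpha$ on $Q_n$. Since $\sum_{Q_n}\tilde q\le|E|$, the claim follows from Markov's inequality. ∎

**Proposition 10.** For every $a>0$ there are $\Lambda,C_a$, depending only on $a$ and $d$, such that for all large integers $r$,
$$\#\{x\in Q_{4r}:|u(x)|>e^{ar}M(r)\}\le C_a\,\nu(\Lambda r).$$

*Proof.* Let $p_n$ be the $n$-step kernel of the lazy random walk $I+\Delta/4d$. It is supported in $Q_n$ and satisfies $p_n(x)\ge cn^{-d/2}e^{-C|x|^2/n}$ for $|x|\le cn$ [HS]. Take $n=\Lambda r$, with the integer $\Lambda$ so large that $p_n\ge e^{-ar/3}$ on $Q_{4r}$ for large $r$.

Take $k=\lfloor\delta r\rfloor$ and $m=4dk$, with $\delta$ so small that $m\le r$ and $(en/m)^m\le e^{ar/3}$. Apply Lemma 9 to $E=\{u<0\}\cap Q_n$. Then $qu\ge0$ on $Q_n$, and $\alpha$ is bounded below in terms of $a$ and $d$.

The coefficients of $\Delta/4d$ have absolute sum $1$. So Lemma 8 gives
$$\sum_xp_n(x)q(x)u(x)=\sum_{j\le m}\binom nj\Big(\frac\Delta{4d}\Big)^j(qu)(0)\le e^{ar/3}M(r).$$
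All terms on the left are nonnegative. Hence $0\le u(x)\le\alpha^{-1}e^{2ar/3}M(r)$ at every $x\in Q_{4r}$ with $q(x)\ge\alpha$. ∎

**Proof of Theorem 1, assuming Theorem 3.** Assume $u\not\equiv0$. Put $a=a_0/17$ and $\beta(r)=\log(M(2r)/M(r))$.

For large $r$ choose $n$ so that, with $L$ as in Theorem 2 and $I=\lfloor r/6n\rfloor$,
$$L^2n\le ar,\qquad(1-1/L)^I\le2^{-d-2}.$$
One can take $n=\lfloor cr\rfloor$ for odd $d$, and $n=\lfloor r(\log r)^{-C}\rfloor$ for even $d$. With suitable constants in Theorem 1, its hypothesis gives $C_a\nu(\Lambda r)\le n^K/L$. By Proposition 10, Theorem 2 then applies around every point of $Q_{3r}$ with $B=e^{ar}M(r)$.

The second inequality in (2) gives $\beta(r)=O(r^d)$. The first shows that $\mu_i=\log^+(M(2r+6ni)/B)$ satisfies $\mu_i\le Ln+(1-1/L)\mu_{i+1}$ for $i<I$. Therefore
$$\beta(r)\le ar+\mu_0\le2ar+2^{-d-2}\big(\beta(r)+\beta(2r)\big).$$
It follows that $\beta(r)\le4ar+2^{-d-1}\beta(2r)$. Iterating, and using $\beta(r)=O(r^d)$, we get $\beta(r)\le8ar$ for all large $r$.

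Summing over dyadic scales gives $M(r)\le e^{17ar}=e^{a_0r}$ for large $r$. Also $\nu(r)=o(r^d)$, because $K<d$. By Theorem 3, $u$ is constant. ∎

## 6. Proof of Theorem 3

Write $\nabla_i=T_i-I$. We use three standard lattice estimates [LL, D]:

- the gradient bound $|\nabla_iu(x)|\le C\rho^{-1}\max_{Q_\rho(x)}|u|$ for $\rho\ge1$;
- Harnack's inequality;
- the bound $f(x)\le C\rho^{-d}\sum_{Q_\rho(x)}f$ for subharmonic $f\ge0$.

**Lemma 11.** For each $H\ge1$ there is $\eta(H)>0$ with the following property. Suppose that $\rho\ge100$, $|u(x)|\le B$, $|u|\le HB$ on $Q_\rho(x)$, and $u<0$ at no more than $\eta\rho^d$ points of $Q_\rho(x)$. Then $|\nabla_iu|\le CB/\rho$ on $Q_{\rho/8}(x)$, with $C$ independent of $H$.

*Proof.* The function $u^-$ is subharmonic, so $u^-\le C\eta HB\le B$ on $Q_{\rho/2}(x)$. Harnack's inequality for $u+B$ gives $|u|\le CB$ on $Q_{\rho/4}(x)$. Apply the gradient bound. ∎

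**Lemma 12** (compare [BCG, Appendix]). There is a power of two $\Lambda_0$ such that, for integers $1\le D\le r$, some real polynomial $p$ of degree less than $D$ satisfies $|u-p|\le e^{-D}M(\Lambda_0r)$ on $Q_{6r}$.

*Proof.* Apply the gradient bound $D$ times with radius $\lfloor\Lambda_0r/2D\rfloor$. This bounds all differences of order $D$ on $Q_{6r}$ by $(CD/\Lambda_0r)^DM(\Lambda_0r)$.

Let $p$ be the Newton polynomial matching the differences of $u$ of order less than $D$ at the lowest corner of $Q_{6r}$. Summing $D$ times along monotone paths bounds $|u-p|$ by $\binom{12dr}{D}\le(12edr/D)^D$ times the preceding quantity. Take $\Lambda_0$ large. ∎

The next lemma is of Donnelly–Fefferman type [DF].

**Lemma 13.** For $\gamma'>0$ and $\ell\ge1$ there is $H$ with the following property. Let $P$ be a complex polynomial of degree at most $D$, with no zeros in $\mathbb R^d$. For all $x\in[-5,5]^d$ outside a set of measure at most $\gamma'$,
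$$|P(x+z)|\le H|P(x)|\qquad(z\in\mathbb C^d,\ |z|_\infty\le\ell/D).\tag{7}$$

*Proof.* First let $g$ be a polynomial in one variable, of degree at most $D$, with nonreal zeros $z_j$. Let $A>0$. For real $s$ outside a set of measure $C/A$,
$$\Big|\sum(s-z_j)^{-1}\Big|\le AD,\qquad\sum|s-z_j|^{-2}\le A^2D^2.$$
For the first bound, treat the zeros in each half-plane separately. The imaginary part of the sum has $L^1$ norm at most $\pi D$, and the real part is its Hilbert transform up to sign. So the weak $(1,1)$ inequality applies. For the second bound, remove the intervals of radius $1/(AD)$ about the points $\operatorname{Re}z_j$, and use Markov's inequality on the rest.

Since $|1+w|\le\exp(\operatorname{Re}w+|w|^2/2)$, such $s$ satisfy $|g(s+\zeta)|\le H_1|g(s)|$ for complex $|\zeta|\le\ell'/D$. Here $\ell'$ is arbitrary and $H_1=\exp(A\ell'+A^2\ell'^2)$.

Apply this on lines with direction $\omega\in[1,2]^d$, taking $A=C/\gamma'$. By Fubini's theorem and Markov's inequality, every $x$ outside a set of measure $\gamma'$ has the following property. For a set of $\omega$ of measure at least $1/2$, we have $|P(x+\zeta\omega)|\le H_1|P(x)|$ whenever $|\zeta|\le\ell'/D$.

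Expand $P(x+z)=\sum P_k(z)$ in homogeneous parts. Cauchy's estimate gives $|P_k(\omega)|\le H_1|P(x)|(D/\ell')^k$ for these $\omega$. By the multivariate Remez inequality [BG] and Bernstein's growth bound, $|P_k|$ is at most $C^k$ times this on the unit polydisc. Take $\ell'=2C\ell$ and sum over $k$. ∎

**Lemma 14.** Let $0<\gamma<1/10$, and let $g$ be a polynomial in one variable, of degree at most $D$, with no real zeros. Suppose that, outside a set $Z\subset\mathbb R$ of measure at most $\gamma$, we have $|g'/g|\le\gamma D$ on $[-2,2]$ and $|g|\le6$ on $[-\frac14,\frac14]$. Then $|g(1)|\le6e^{C\sqrt\gamma D}$.

*Proof.* Assume $g$ is nonconstant. Reflect its zeros into the lower half-plane, obtaining $h$ with $|h|=|g|$ on $\mathbb R$. Put $y=\sqrt\gamma$. Remez's inequality [BE, §5.1] gives $|h|\le6e^{CyD}$ on $[-\frac14,\frac14]$. Bernstein's growth bound then gives $|h(iy)|\le6e^{CyD}$.

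The function $G=h'/h$ has negative imaginary part in the closed upper half-plane. So
$$\phi=\arg\big(i(G-\gamma D)\big)=\arctan\frac{\operatorname{Re}G-\gamma D}{|\operatorname{Im}G|}$$
is harmonic there and bounded by $\pi/2$ in modulus. On $\mathbb R$ we have $\operatorname{Re}G=\operatorname{Re}(g'/g)$, so $\phi\le0$ on $[-2,2]\setminus Z$.

Seen from $x+iy$ with $0\le x\le1$, the rest of $\mathbb R$ has harmonic measure at most $\gamma/(\pi y)+2y/\pi\le y$. At these points, therefore,
$$\operatorname{Re}G\le\gamma D+Cy\,|\operatorname{Im}G|.$$
Integrate over $0\le x\le1$, using $\int_{\mathbb R}|\operatorname{Im}G(x+iy)|\,dx\le\pi D$. This gives $|h(1+iy)|\le e^{CyD}|h(iy)|$. Finally $|g(1)|=|h(1)|\le|h(1+iy)|$. ∎

**Proof of Theorem 3.** We choose constants, depending only on $d$, in this order: $\gamma$ small, $\gamma'$ small, $\ell$ large, $H\ge32$ from Lemma 13, $N_0$ large, and finally $a_0,\varepsilon_0$ small. Suppose $u$ is nonconstant.

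**Step 1: choosing a scale.** Let $\beta_j=\log(M(2^{j+1})/M(2^j))$. By the gradient bound, $M(r)\ge c_ur$ for large $r$, with $c_u>0$. So $\beta_j\ge1/2$ infinitely often. Also $\beta_j\le2a_02^j$ for large $j$.

Take a large $j_0$ with $\beta_{j_0}\ge1/2$, and let $j\ge j_0$ maximize $4^{-j}\beta_j$. Put $r=2^j$ and $N=\beta_j$, and normalize $M(r)=1$. Then
$$\tfrac12\le N\le2a_0r,\qquad M(2r)=e^N,\qquad M(\Lambda r)\le e^{\Lambda^2N}$$
for every power of two $\Lambda$.

In fact $N\ge N_0$. Otherwise fix a large power of two $\Lambda$. If $\varepsilon_0\le\eta(e^{\Lambda^2N_0})$, then Lemma 11 on $Q_{\Lambda r}$ gives $M(2r)\le1+C/\Lambda<e^{1/2}$, a contradiction.

Put $D=\lceil(\Lambda_0^2+1)N\rceil$, which is at most $r$ for small $a_0$. Lemma 12 gives $p$ with $|u-p|\le e^{-N}$ on $Q_{6r}$. Put
$$P(x)=p(rx)+\sqrt{-1},\qquad\rho=\ell r/D.$$
Our choices ensure that $\rho\le r$, that $e^{-N}\le1/H$, and that $\rho/H$ is as large as we wish.

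**Step 2: the logarithmic gradient of $P$ is usually small.** For $x\in[-5,5]^d$ let $x'$ be a lattice point nearest to $rx$. Call $x$ *good* if (7) holds and $u<0$ at no more than $\eta(H)(\rho/2)^d$ points of $Q_{\rho/2}(x')$. By Lemma 13 and averaging, the other points have measure at most $\gamma'+C\varepsilon_0/\eta(H)\le2\gamma'$.

Let $x$ be good and put $B=|P(x)|\ge1$. Within sup-distance $\rho/2$ of $rx$, Cauchy's estimates bound the first and second derivatives of $p$ by $CHB/\rho$ and $CHB/\rho^2$. In particular $|p(x')-p(rx)|\le B/2$. Hence $|u(x')|\le3B$. Also $|u|\le2HB$ on $Q_{\rho/2}(x')$ by (7).

Lemma 11 now gives $|\nabla_iu|\le CB/\rho$ on $Q_{\rho/16}(x')$. With $k=\lceil\rho/H\rceil$, Taylor's formula yields
$$|\partial_ip(x')|\le\frac{|u(x'+ke_i)-u(x')|+2e^{-N}}k+\frac{CHBk}{\rho^2}\le\frac{CB}\rho.$$
By the bound on second derivatives, the same estimate holds at $rx$. Thus
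$$|\operatorname{grad}P(x)|\le C\,(D/\ell)\,|P(x)|,\tag{8}$$
with $C$ independent of $H$. If moreover $x\in[-1,1]^d$, then $|u(x')|\le1$. In that case $B\le3+B/2$, so $|P(x)|\le6$.

**Step 3: restriction to a line.** Choose $x_0\in[-2,2]^d$ with $|u(rx_0)|=e^N$. For $y\in[-\frac14,\frac14]^d$ consider the points $y+s(x_0-y)$. They lie in $[-5,5]^d$ for $|s|\le2$, and in $[-1,1]^d$ for $|s|\le\frac14$.

For fixed $s$, this map of $y$ multiplies volume by $|1-s|^d$. So the set of $s\in[-2,2]$ giving a point that is not good has average measure at most
$$\gamma/2+C\gamma^{-d}\gamma'\le\gamma.$$
Fix $y$ for which this measure is at most $\gamma$. By (8), for large $\ell$ the polynomial $g(s)=P(y+s(x_0-y))$ satisfies the hypotheses of Lemma 14. Since $D\le(\Lambda_0^2+2)N$ and $\gamma$ is small,
$$e^N-1\le|g(1)|\le6e^{C\sqrt\gamma D}\le6e^{N/2}.$$
This is false for $N\ge N_0\ge4$. Theorem 3 follows, and with it Theorem 1. ∎

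## References

[B] A. Bou-Rabee, *Stationary harmonic functions on lattices are constant*, arXiv:2611.39828.

[BCG] A. Bou-Rabee, W. Cooperman, S. Ganguly, *Unique continuation on planar graphs*, Discrete Analysis 2025:16.

[BE] P. Borwein, T. Erdélyi, *Polynomials and Polynomial Inequalities*, Springer, 1995.

[BG] Yu. Brudnyi, M. Ganzburg, *On an extremal problem for polynomials in n variables*, Math. USSR Izv. 7 (1973).

[BLMS] L. Buhovsky, A. Logunov, E. Malinnikova, M. Sodin, *A discrete harmonic function bounded on a large portion of ℤ² is constant*, Duke Math. J. 171 (2022), 1349–1378.

[D] T. Delmotte, *Inégalité de Harnack elliptique sur les graphes*, Colloq. Math. 72 (1997).

[DF] H. Donnelly, C. Fefferman, *Nodal sets of eigenfunctions on Riemannian manifolds*, Invent. Math. 93 (1988).

[GGM] J. Gaitan Montejo, C. Garzón, J. Madrid, *On discrete harmonic functions with non-negativity on a large portion of ℤ²*, arXiv:2611.17483.

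[HS] W. Hebisch, L. Saloff-Coste, *Gaussian estimates for Markov chains and random walks on groups*, Ann. Probab. 21 (1993).

[KM] S. Karlin, J. McGregor, *Coincidence probabilities*, Pacific J. Math. 9 (1959).

[Ko] E. Kolchin, *Algebraic groups and algebraic dependence*, Amer. J. Math. 90 (1968).

[Li] L. Li, *Discrete unique continuation on simplex*, arXiv:2608.02707.

[LL] G. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.

[LSZ] S. Liu, Y. Shi, Z. Zhang, *Quantitative unique continuation on simplex and ℤⁿ*, arXiv:2608.11602.

[LZ] L. Li, L. Zhang, *Anderson–Bernoulli localization on the 3D lattice and discrete unique continuation principle*, Duke Math. J. 171 (2022).

[PS] M. van der Put, M. Singer, *Galois Theory of Linear Differential Equations*, Springer, 2003.

[S] A. Shidlovskii, *Transcendental Numbers*, de Gruyter, 1989.

[W] Y. Wang, *Sparse supports of lattice eigenfunctions: quantitative growth and algebraic rigidity*, arXiv:2608.01673.
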